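\documentclass[reqno,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}


\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}

\theoremstyle{definition}
\newtheorem*{definition}{Definition}

\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\F{{\mathbb F}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\R{{\mathbb R}}
\def\CC{{\mathcal C}}
\def\Hel{\operatorname{Hel}}
\def\Ord{\operatorname{Ord}}

\title{Asymptotic concordance invariants beyond helicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract} Truncations of the knot Floer complex give a sequence of concordance invariants $\delta_1,\delta_2,\ldots$ of knots. We prove that each of them has a linear growth rate along almost every orbit of an ergodic volume-preserving vector field with finitely many zeros on a compact domain of $\R^3$. These rates $c_1,c_2,\ldots$ are invariant under volume- and orientation-preserving homeomorphisms. None of them is a function of the helicity and of the preceding ones. They recover the helicity through a Weyl law: when $\Hel\geq0$, we have $c_k=\sqrt{2k\Hel}+O(k^{1/3})$.
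\end{abstract}

\maketitle

\section{Introduction}

Arnold interpreted the helicity of a volume-preserving vector field as the asymptotic linking number of its orbits~\cite{A}. This suggests a general way of producing invariants of vector fields: close up a long piece of orbit, evaluate a knot invariant, and divide by a power of the time. For ergodic fields, the procedure has led back to helicity almost every time. This happened for the signature, by work of Gambaudo and Ghys~\cite{GG}, and for all Vassiliev invariants, by work of Baader and March\'e~\cite{BM}. Baader~\cite{B1} proved the same for the slice genus and for all linear saddle invariants, a class containing many of the usual concordance invariants. Helicity is also the only regular integral invariant~\cite{EPT}. The exception is the trunk, studied by Dehornoy and Rechtman~\cite{DR}. It contributes one further number, and it is not a concordance invariant. In this paper we show that concordance invariants give infinitely many independent asymptotic invariants, from which the helicity can be recovered.

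Let $\F=\Z/2$, and let $\CC(K)$ be the knot Floer complex of a knot $K$, a free bigraded complex over $\F[U,V]$ (\cite{OS1}, \cite{Ra}, see also~\cite{Z}). The variables $U,V$ have Maslov degrees $-2,0$ and Alexander degrees $-1,1$. Once $V$ is inverted, $\CC(K)$ is homotopy equivalent to $\F[U,V^{\pm1}]$, with $1$ in bidegree $(0,0)$. For each $k\geq0$ we thus have a localization map
$$H_*\big(\CC(K)/U^{k+1}\big)\longrightarrow \F[U,V^{\pm1}]/U^{k+1}.$$

\begin{definition} Let $\tau_k(K)$ be the least integer $s$ such that $U^kV^s$ lies in the image of this map, and put
$$\delta_k(K)=\tau_0(K)-\tau_k(K).$$
\end{definition}

The number $\tau_0$ is the Ozsv\'ath--Szab\'o invariant $\tau$. Multiplication by $U$ shows that $0\leq\delta_1\leq\delta_2\leq\cdots$. Concordance invariants of this kind, defined by truncation, were introduced by Truong~\cite{T}.

Throughout, $G\subset\R^3$ is a compact domain with smooth boundary, and $\mu$ is its volume, normalized to total mass one. By an \emph{ergodic field} we mean a smooth vector field $X$ on $G$, tangent to $\partial G$, with finitely many zeros, whose flow $\phi_t$ preserves $\mu$ and is ergodic. This includes the fields considered in~\cite{B1}. Let $K(T,x)$ be the orbit of $x$ over the time interval $[0,T]$, closed up by a straight segment. It is embedded for almost all $(T,x)$, see~\cite{GG}, and limits in $T$ are taken over the values for which it is embedded. The helicity is
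$$\Hel(X)=\frac1{4\pi}\iint\frac{\det(X(x),X(y),x-y)}{|x-y|^3}\,d\mu(x)\,d\mu(y).$$

\begin{theorem} Let $X$ be an ergodic field and $k\geq1$. There is a real number $c_k(X)$ such that for almost all $x\in G$
$$\lim_{T\to\infty}\frac1T\,\delta_k(K(T,x))=c_k(X).$$
If a volume- and orientation-preserving homeomorphism of $\R^3$ conjugates the flows of two ergodic fields $X$, $X'$, then $c_k(X)=c_k(X')$.
\end{theorem}

Note the normalization by $T$. At the order $T^2$ studied in~\cite{B1}, the invariants $\tau_k$ cannot be told apart. One order lower, each of them carries new information.

\begin{theorem} For every $k\geq1$ there are nowhere vanishing ergodic fields $X$, $X'$ on solid tori in $\R^3$ with
$$\Hel(X)=\Hel(X'),\qquad c_j(X)=c_j(X')\ \text{ for } j<k,\qquad c_k(X)\neq c_k(X').$$
Moreover, the functions $c_k$ are linearly independent on the set of ergodic fields of a fixed unknotted solid torus.
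\end{theorem}

Helicity reappears in the growth of the sequence $c_k$. We write $t_+=\max(t,0)$.

\begin{theorem} For every ergodic field $X$, as $k\to\infty$,
$$c_k(X)=\sqrt{2k\Hel(X)_+}+O(k^{1/3}).$$
In particular, if $\bar X$ is the mirror image of $X$, then
$$\Hel(X)=\lim_{k\to\infty}\frac{c_k(X)^2-c_k(\bar X)^2}{2k}.$$
\end{theorem}

Theorem~3 has the form of the Weyl law of Cristofaro-Gardiner, Hutchings and Ramos for the spectrum of embedded contact homology~\cite{CHR}. Indeed, on the unknotted examples of Theorem~2, the numbers $c_k$ are exactly Hutchings' ECH capacities of an ellipsoid~\cite{Hu}. Our invariants, however, require no contact form, and they are read off from a single orbit. Theorems~1 and~3 also imply that the helicity of ergodic fields is a topological invariant. For nowhere vanishing exact fields on closed manifolds, ergodic or not, such invariance was proved by Edtmair and Seyfaddini~\cite{ES}.

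Like Baader's proofs, ours cut orbit knots into pieces by saddle point moves. His decomposition uses a number of moves proportional to $T$, which is the size of the quantity we want to measure. We therefore cut only inside balls that the orbit seldom visits, as in Rokhlin's lemma. What remains is a cable of a fixed graph, and $\delta_k$ is nearly homogeneous under cabling. Section~2 collects the input from Floer homology, and Section~3 treats cables of graphs. Theorem~1 is proved in Section~4. In Section~5 we compute the examples needed for Theorem~2. Theorem~3 is the subject of Section~6.

\section{Truncated concordance invariants}

Let $\Ord(K)$ be the least $N\geq0$ such that $V^N$ annihilates the $V$-torsion of $H_*(\CC(K)/U)$. We write $-K$ for the reversed mirror image of $K$. We will use the following known facts.

\begin{enumerate}
\item[(F1)] $\CC(K\# K')\simeq\CC(K)\otimes\CC(K')$, see~\cite{OS1}.
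\item[(F2)] A connected cobordism of genus $g$ from $K$ to $K'$ induces a chain map $\CC(K)\to\CC(K')$ which becomes multiplication by $V^g$ when $V$ is inverted (Zemke~\cite{Z}).
\item[(F3)] $\Ord(K)$ is smaller than the bridge number of $K$. Further, $\Ord(-K)=\Ord(K)$ and $\Ord(K\#K')=\max(\Ord(K),\Ord(K'))$ (Juh\'asz, Miller and Zemke~\cite{JMZ}).
\item[(F4)] Let $K$ be an algebraic knot of genus $g$, for instance a positive torus knot, with semigroup $\{0=s_0<s_1<\cdots\}$. Then $\CC(K)$ is a staircase complex, namely a free resolution of the ideal generated by the monomials $U^lV^{g-s_l+l}$, $l\geq0$ (\cite{OS2}, \cite{H2}, \cite{BL}).
\item[(F5)] A knot $J$ and its cable $J_{q,q+1}$ have Heegaard diagrams which differ only in the position of the second base point. The Alexander gradings $A$, $A'$ of their common generators satisfy
$$0\leq A'-qA-\tfrac12q(q-1)\leq q-1$$
(Chen~\cite[Proposition~3.2]{C}, extending Hedden~\cite{H1}, \cite{H2}).
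\end{enumerate}

\begin{lemma} Let $k\geq0$.
\begin{enumerate}
\item[i)] If $K$, $K'$ are joined by a connected cobordism of genus $g$, then $|\tau_k(K)-\tau_k(K')|\leq g$.
\item[ii)] $|\delta_k(K\#W)-\delta_k(K)|\leq k\Ord(W)$ for all knots $K$, $W$.
\item[iii)] If $K$ is algebraic, then $\delta_k(K)=s_k-k$ and $\delta_k(-K)=0$.
\item[iv)] $|\delta_k(J_{q,q+1})-q\,\delta_k(J)|\leq(k+1)q$ for all knots $J$.
\end{enumerate}
\end{lemma}

\begin{proof} Statement (i) follows from (F2). In particular, $\tau_k$ is a concordance invariant.

For (ii), put $\CC=\CC(W)$ and $N=\Ord(W)$. The connecting homomorphism of
$$0\to\CC/U\xrightarrow{\ U^j\ }\CC/U^{j+1}\to\CC/U^j\to0$$
vanishes when $V$ is inverted, so its image is annihilated by $V^N$. Hence $V^N$ times any class of $H_*(\CC/U^j)$ lifts to $H_*(\CC/U^{j+1})$. Start with a homogeneous class localizing to $V^{\tau(W)}$ and lift it $k$ times. We get a homogeneous class of $H_*(\CC/U^{k+1})$ which localizes to $V^{\tau(W)+kN}$. Tensoring with it gives
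$$\tau_k(K\#W)\leq\tau_k(K)+\tau(W)+kN.$$
The same inequality for the pair $K\#W$, $-W$ gives the opposite bound. Since $\tau$ is additive, (ii) follows.

In (iii), the image of the localization map is the reduction of the ideal in (F4), so $\tau_k(K)=g-s_k+k$. The complex $\CC(K)$ has a cycle localizing to $V^g$. Tensoring with it gives $0=\tau_k(-K\#K)\leq\tau_k(-K)+g$. On the other hand, $\tau_k(-K)\leq\tau(-K)=-g$.

For (iv), set $V=1$ and filter the truncated complex by placing $U^i\mathbf x$, $0\leq i\leq k$, at level $A(\mathbf x)-i$. Then $\tau_k-k$ is the least level at which the class $U^k$ is represented. By (F5), the knots $J$ and $J_{q,q+1}$ give two filtrations of one complex, and
$$0\leq(A'-i)-q(A-i)-\tfrac12q(q-1)\leq(k+1)(q-1).$$
Thus $\tau_k(J_{q,q+1})-q\tau_k(J)-\frac12q(q-1)$ lies between $-k(q-1)$ and $q-1$. Now subtract this from the corresponding quantity for $k=0$.
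\end{proof}

From now on $k\geq1$. All links are oriented, $|L|$ is the number of components of $L$, and $\sqcup$ denotes split union. An empty link is to be read as an unknot. Let $d(L,L')$ be the least number of saddle point moves (oriented band moves) leading from $L$ to $L'$. For each link $L$ we choose a knot obtained from it by $|L|-1$ moves, and we let $\delta_k(L)$ be the value of $\delta_k$ on that knot. A sequence of $n$ moves between two knots is a connected cobordism of genus $n/2$. So Lemma~1(i) gives
\begin{equation}
|\delta_k(L)-\delta_k(L')|\leq d(L,L')+|L|+|L'|.
\label{lip}
\end{equation}

Next, let $W$ be a split union of any number of links, each of bridge number at most $b$. Then
\begin{equation}
|\delta_k(L\sqcup W)-\delta_k(L)|\leq kb+2|L|+2|W|.
\label{split}
\end{equation}
To see this, note that two components of a link in bridge position can be merged by one move without changing the number of bridges: bring two strands of equal direction next to each other in the bridge sphere and insert a crossing. In this way each summand of $W$ becomes a knot with $\Ord<b$. By (F3) their connected sum also has $\Ord<b$, and Lemma~1(i), (ii) give (\ref{split}).

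\section{Links carried by a graph}

In this section $C$ denotes universal constants. Let $t$ be a tangle in a ball $B$, possibly with closed components. Its \emph{cost} $b(t)$ is the least number of local minima of the radial function on $t$, over all identifications of $B$ with a round ball that put $t$ in Morse position. The cost is at least the number of components of $t$. Equality holds for \emph{trivial} tangles, those which consist of arcs that can be pushed simultaneously into $\partial B$.

\begin{lemma} Let $B\subset\R^3$ be a cube or a smooth ball with positively curved boundary. Let $t\subset B$ be a tangle with $m$ arcs, transverse to $\partial B$ and missing its edges. For a generic linear function $h$, the cost of $t$ is at most the number of local minima of $h|_t$, endpoints included. In particular $b(t)\leq2m+\kappa(t)$, where $\kappa$ is the total curvature.
\end{lemma}

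\begin{proof} Choose a function $\psi$ on the interior of $B$ with positive definite Hessian and a logarithmic pole along $\partial B$. The level sets of $h+\eta\psi$ are nested spheres, and a high level cuts off a collar of $\partial B$ in which $t$ is a product. For small $\eta>0$, the restriction of $h+\eta\psi$ to $t$ has one local minimum near each local minimum of $h|_t$, and no others. Finally, the mean number of interior critical points of $h|_t$, over all directions, is $\kappa(t)/\pi$ (Milnor~\cite{Mi}).
\end{proof}

\begin{lemma}
\begin{enumerate}
\item[i)] Suppose that a link $L$ meets a ball in a tangle $t$ with $m$ arcs. Let $L_0$ be obtained by replacing $t$ with a trivial tangle $s$ having the same oriented endpoints. Let $W$ be the link obtained by gluing $t$ to the reversed mirror image of $s$. Then $d(L,L_0\sqcup W)\leq m$, and the bridge number of $W$ is at most $b(t)$.
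\item[ii)] Suppose that $L$, $L'$ agree outside a union of disjoint balls which meets all their components. If the tangles of each link in these balls have total cost at most $b$, then $|\delta_k(L)-\delta_k(L')|\leq Ckb$.
\end{enumerate}
\end{lemma}

\begin{proof} Push $s$ into the boundary sphere and perform a saddle point move along each of its $m$ arcs. The resulting link misses the sphere, with $L_0$ outside and $W$ inside. The radial function of the ball extends to a height function on $S^3$ for which each arc of the mirrored $s$ has one maximum and no minimum. This proves (i). For (ii), apply (i) in all the balls, using the same trivial tangles for $L$ and $L'$. Then use (\ref{lip}) and (\ref{split}).
\end{proof}

A \emph{frame} consists of finitely many disjoint balls $B_j\subset S^3$ and finitely many disjoint oriented arcs $e_1,\ldots,e_N$, properly embedded in the exterior $M$ of the balls. It defines a directed graph $\Gamma$ whose vertices are the balls. A \emph{weight} is a vector $m\in\R_{\geq0}^N$ for which inflow equals outflow at each vertex. We put $\|m\|=\sum m_i$.

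A link $L$ is \emph{carried with weight $m$} if, after an isotopy preserving each ball, $L\cap M$ consists of $m_i$ parallel copies of $e_i$ for each $i$. The endpoints may move during this isotopy, so no framing of the arcs is needed. The \emph{cost} of $L$ is $\sum_jb(L\cap B_j)$, which is at least $\|m\|$.

\begin{proposition} Let $K_n$ be knots carried by a fixed frame, with weights $m_n$ and costs at most $\beta T_n$, where $T_n\to\infty$. Suppose that $m_n/T_n$ converges to a nonzero weight $p$ with connected support. Then the sequence $\delta_k(K_n)/T_n$ is bounded, and its limit points differ by at most $Ck\beta$.
\end{proposition}

The point is that $C$ does not depend on the frame. Constants which do depend on it are denoted by $C_\Gamma$.

\begin{proof} Embed $\Gamma$ by prolonging the arcs radially to the centres of the balls. For each integral weight $m$, choose a link $L(m)$ in a thin neighbourhood of $\Gamma$, carried with weight $m$ and having trivial tangles in the balls. By Lemma~3(ii), any link $L$ of weight $m$ and cost $b$ satisfies
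\begin{equation}
|\delta_k(L)-\delta_k(L(m))|\leq Ckb.
\label{sameweight}
\end{equation}

We claim that for all integral weights $m$, $u$,
\begin{equation}
|\delta_k(L(m+u))-\delta_k(L(m))|\leq Ck\|m\|+C_\Gamma k\|u\|.
\label{add}
\end{equation}
For each simple directed cycle of $\Gamma$, fix a knot running parallel to it, with one radial minimum in each ball it visits. We take these knots disjoint from $\Gamma$ and from one another, call their union $\Lambda$, and fix a diagram of $\Gamma\cup\Lambda$. The weight $u$ is a sum of at most $\|u\|$ simple cycles. Let $\Lambda(u)$ consist of the corresponding numbers of parallel copies of the components of $\Lambda$. The link $L(m)\cup\Lambda(u)$ has weight $m+u$ and cost $\|m+u\|$. By (\ref{sameweight}) we may use it in place of $L(m+u)$.

Whenever a strand of $\Lambda(u)$ passes under an edge of $\Gamma$, one saddle point move makes it pass over and leaves behind a small meridian of that edge. After at most $C_\Gamma\|u\|$ moves we reach a split link $L'\sqcup\Lambda'$. Here $\Lambda'$ consists of at most $\|u\|$ parallels of the components of a fixed link, so its bridge number is at most $C_\Gamma\|u\|$. The link $L'$ is the union of $L(m)$ and the meridians. Slide the meridians along the edges into the balls, where each adds at most one to the cost. Then $L'$ has weight $m$ and cost at most $\|m\|+C_\Gamma\|u\|$. Now (\ref{lip}), (\ref{split}) and (\ref{sameweight}) give (\ref{add}).

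Let $\eta>0$. The weights with the same support as $p$ form an open cone in a rational subspace. Hence there are an integral weight $m$ with that support and a number $\lambda>0$ such that $\lambda m_i<p_i$ on the support and $\|p-\lambda m\|<\eta$. Since the support is connected, some closed directed path runs through each $e_i$ exactly $m_i$ times. Every matching of incoming with outgoing endpoints is realized by a trivial tangle, so there is a \emph{knot} $J$ of weight $m$ with trivial tangles.

Put $q=\lfloor\lambda T_n\rfloor$. The cable $J_{q,q+1}$ is carried with weight $qm$ and cost $q\|m\|$. For large $n$, the vector $u=m_n-qm$ is a weight, $\|u\|\leq\eta T_n$, and $q\leq q\|m\|\leq\beta T_n$. From (\ref{sameweight}), (\ref{add}) and Lemma~1(iv) we obtain
$$\limsup_{n\to\infty}\Big|\frac{\delta_k(K_n)}{T_n}-\lambda\,\delta_k(J)\Big|\leq Ck\beta+C_\Gamma k\eta.$$
As $\eta$ is arbitrary, the proposition follows.
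\end{proof}

\section{Proof of Theorem~1}

Fix an ergodic field $X$. From now on, constants $C$ may depend on $X$, but not on $k$. The examples of Section~5 require a statement somewhat more general than Theorem~1. We say that a sequence of knots $K_n$, together with times $T_n\to\infty$, \emph{approximates} $X$ if the following hold:
\begin{enumerate}
\item[a)] $K_n$ consists of a closing arc and an orbit segment of duration $T_n$ of a smooth field $X_n$ on $G$, tangent to $\partial G$, and $X_n\to X$ in the $C^\infty$ topology;
\item[b)] the time averages along these orbit segments converge weakly to $\mu$;
\item[c)] the closing arc is a point, a straight segment, or a path with two edges whose Hausdorff distance from the straight segment tends to zero.
\end{enumerate}
The last option in (c) lets us close up any embedded orbit segment to a knot in general position.

\begin{proposition} There is a number $c_k(X)$ such that $\delta_k(K_n)/T_n\to c_k(X)$ for every sequence approximating $X$.
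\end{proposition}

By Birkhoff's theorem almost every orbit is equidistributed, so this contains the first part of Theorem~1.

Extend $X$ smoothly to $S^3=\R^3\cup\{\infty\}$ so that $X(\infty)\neq0$ and the zeros outside $G$ are nondegenerate. These zeros can accumulate only at zeros in $G$. We regard $\mu$ as a measure on $S^3$. The \emph{flux} through a surface $S$ is the integral of $|X\cdot\mathbf n|$ over $S\cap G$, divided by the volume of $G$.

\begin{lemma} Let $\epsilon>0$, and let $\sigma$ be a segment with endpoints in $G$, possibly a single point. There is a finite family of disjoint smooth balls, each called either \emph{thick} or \emph{flat}, with these properties:
\begin{enumerate}
\item[i)] The thick balls have positively curved boundary in $\R^3$ and total measure less than $\epsilon$. One of them, $B_1$, contains $\sigma$ in its interior.
\item[ii)] Each flat ball has positively curved boundary in a chart where $X=\partial/\partial z$.
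\item[iii)] The total flux through the boundaries is less than $\epsilon$.
\item[iv)] The compact exterior $M$ of the balls contains no complete orbit.
\end{enumerate}
\end{lemma}

\begin{proof} Let $B_1$ be a thin ellipsoid around $\sigma$. Put small round balls around the remaining zeros in $G$, and then around the finitely many zeros still uncovered, with no zeros on the boundaries. These are the thick balls. Their total measure and flux are as small as we wish. After a small perturbation, no orbit lies in one of their boundaries.

Let $Z$ be the set of points whose orbit misses the interiors of the thick balls. It is compact and invariant, and it contains no zero. As $\mu(B_1)>0$, ergodicity gives $\mu(Z)=0$. Each orbit in $Z$ has a point outside the thick balls. By compactness, there are finitely many discs transverse to $X$ and disjoint from the thick balls whose interiors meet all orbits in $Z$. Subdividing the discs and shifting the pieces along the flow, we make them disjoint.

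The intersection of $Z$ with each disc is compact and has zero flux. It can therefore be covered by finitely many small open round discs of arbitrarily small total flux. Shift these by distinct small times, and enclose them in disjoint thin ellipsoids in flow box coordinates. These are the flat balls.
\end{proof}

The $\omega$-limit set of a half-orbit in $M$ would contain a complete orbit. So by (iv) and compactness, all orbits leave $M$ in bounded time, and the same holds for a small compact neighbourhood of $M$. In particular, (i)--(iv) persist under small perturbations of the spheres.

Let $\rho$ be a defining function of $\partial M$. By the multijet transversality theorem, a generic perturbation has the following properties.
\begin{enumerate}
\item[v)] The tangency locus $\Sigma=\{\rho=X\rho=0\}$ is a closed $1$-manifold. On it, $X^2\rho$ vanishes at finitely many points, and $X^3\rho\neq0$ there.
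\item[vi)] Only finitely many orbit segments in $M$ join two distinct points of $\Sigma$.
\end{enumerate}
In (vi), transversality makes the pairs of endpoints isolated. They cannot accumulate on the diagonal, since the limit would be either a contact excluded by (v) or a periodic orbit in $M$.

Let $\mathcal U\subset\partial M$ be the open set of points where the orbit enters $M$ transversely and next meets $\partial M$ transversely.

\begin{lemma} The set $\mathcal U$ has finitely many components.
\end{lemma}

\begin{proof} Every frontier point of $\mathcal U$ lies on a maximal orbit segment in $M$ which meets $\Sigma$. (Such a segment may be a single point.) Call it \emph{simple} if it meets $\Sigma$ exactly once, at a point where $X^2\rho\neq0$. By (v) and (vi), all but finitely many of these segments are simple. The simple ones are thus parametrized by finitely many arcs and circles in $\Sigma$.

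Near the tangency point of a simple segment, $\mathcal U$ is a half-disc. If the segment is not a point, then near its initial point $\mathcal U$ is the complement of a smooth arc, and near its final point $\mathcal U$ is empty. So at most three components of $\mathcal U$ are adjacent to a simple segment, and they do not change when the segment varies continuously. Hence only finitely many components are adjacent to a simple segment. Any other component has finite frontier, so it is a whole sphere minus a finite set.
\end{proof}

Let $F_1,\ldots,F_N$ be the components of $\mathcal U$. The orbit segments in $M$ starting in $F_i$ fill a product $F_i\times[0,1]$, and these products are disjoint. Choose one segment $e_i$ in each. This defines a frame.

Suppose that a knot is transverse to $\partial M$ and meets $M$ in orbit segments of $X$, of which $m_i$ start in $F_i$. Then it is carried with weight $m$. Indeed, as $F_i$ is connected, a compactly supported isotopy of $F_i$ brings the $m_i$ starting points into standard position next to that of $e_i$. We extend this isotopy as a product over $F_i\times[0,1]$, and then over the balls.

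\begin{proof}[Proof of Proposition~2] Assume first that the closing arcs accumulate only in one segment $\sigma$ with endpoints in $G$. Given a small $\epsilon>0$, choose balls as in Lemma~4.

\emph{Step 1: we may assume that $X_n=X$ near $M$.} We use Moser's method, together with the fact that the cohomological equation is solvable on a compact set without complete orbits (compare~\cite{DH}). Extend the $X_n$ to $S^3$ so that still $X_n\to X$. Choose compact neighbourhoods $M'\subset\operatorname{int}M''$ of $M$ containing no complete orbit. There are finitely many functions $\chi_a$ with sum $1$ on $M''$, and times $s_a>0$, such that $\phi_{s_a}(\operatorname{supp}\chi_a)$ misses $M''$.

Put $Y=X_n-X$. For $0\leq r\leq1$, let $\phi^r_s$ be the flow of $X+rY$, and set
$$\xi_r=\sum_a\int_0^{s_a}(\phi^r_s)_*(\chi_aY)\,ds.$$
For large $n$ we have, on $M''$,
$$[X+rY,\xi_r]=\sum_a\big(\chi_aY-(\phi^r_{s_a})_*(\chi_aY)\big)=Y.$$
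The isotopy $h_r$ generated by $\xi_r$ tends smoothly to the identity as $n\to\infty$. For large $n$ it satisfies $\frac d{dr}h_r^*(X+rY)=0$ on $M'$. We replace $X_n$ by $h_1^*X_n$ and $K_n$ by $h_1^{-1}(K_n)$. The fields still converge to $X$ and the orbit segments still equidistribute. For large $n$ the closing arcs lie in $B_1$ and have bounded total curvature.

Now perturb the spheres inside $M'$ so that (v) and (vi) hold and all $K_n$ are transverse to them. The knots $K_n$ are then carried by the frame constructed above, with weights $m_n$.

\emph{Step 2: the normalized weights converge.} Fix a small $\eta>0$, and let $g_i(y)$ be the number of $s\in[0,\eta)$ with $\phi_s(y)\in F_i$. By (v), $g_i$ is bounded. It is continuous at $y$ whenever the orbit of $y$ misses $\Sigma$ and $y,\phi_\eta(y)\notin\partial M$, hence $\mu$-almost everywhere. The integral of $g_i/\eta$ along the orbit segment of $K_n$ is $m_{n,i}+O(1)$. By weak convergence,
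$$\frac{m_{n,i}}{T_n}\longrightarrow p_i=\frac1\eta\int g_i\,d\mu,$$
which is the flux through $F_i$. Thus $\|p\|<\epsilon$. We have $p_i>0$ exactly when $F_i$ meets $G$. An orbit which is dense in $G$ and misses $\Sigma$ runs through exactly these edges. So the support of $p$ is nonempty and connected.

\emph{Step 3: the cost is small.} In a flat ball, $z$ increases along $K_n$ for large $n$. By Lemma~2, the cost there is the number of arcs. Along an orbit of $X_n$, the unit tangent vector has speed at most $\|DX_n\|$. Hence the total curvature of $K_n$ in the thick balls is at most $C\epsilon T_n$ for large $n$. By Lemma~2 and Step~2, the cost of $K_n$ is at most $C\epsilon T_n$.

Proposition~1 now shows that $\delta_k(K_n)/T_n$ is bounded and that its limit points differ by at most $Ck\epsilon$. Since $\epsilon$ is arbitrary, the sequence converges.

\emph{Step 4: the limit is always the same.} Two sequences belonging to the same $\sigma$ can be interleaved, so they have the same limit $c(\sigma)$. For every $y\in G$ there is a sequence belonging to $\{y\}$: take long pieces of an equidistributed orbit which begin and end ever closer to $y$. It also belongs to every segment containing $y$. Hence $c(\{y\})=c([y,y'])=c(\{y'\})$ for all $y,y'\in G$. Finally, every subsequence of an approximating sequence has a further subsequence whose closing arcs converge to a segment.
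\end{proof}

It remains to prove the topological invariance. Let $x$ be an interior point with equidistributed orbit, and let $\epsilon>0$. In a flow box where $X=\partial/\partial z$, choose a small round ball $B$ centred at $x$ and transverse to the orbit. We take it so small that the orbit enters it at most $\epsilon T$ times up to time $T$, for large $T$. Let $D$ be a much smaller horizontal disc centred at $x$.

If $\phi_T(x)$ lies in the interior of $D$, close the orbit by an arbitrary smooth arc in $D$ which avoids the other strands. Call the resulting knot $K$. After tilting the arc, $z$ increases along $K\cap B$. By Lemmas~2 and~3(ii), replacing the arc by one of type (c) changes $\delta_k$ by at most $Ck\epsilon T$. Proposition~2 therefore gives
\begin{equation}
|\delta_k(K)/T-c_k(X)|\leq Ck\epsilon
\label{anyarc}
\end{equation}
for all large return times $T$, whatever the arc.

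Let $h$ conjugate $X$ to $X'$ as in the theorem. The orbit of $x'=h(x)$ is equidistributed. Choose $B'$, $D'$ at $x'$ in the same way, and then shrink $D$. In the flow box at $x'$, the topological disc $h(D)$ meets each vertical line at most once. It is thus the graph of a small continuous function over part of $D'$. We flatten it into $D'$ by a homeomorphism supported in $B'$ which fixes $x'$ and preserves each vertical line.

This turns $h(K)$ into an orbit segment of $x'$ of duration $T+O(1)$, closed by a topological arc in $D'$. An isotopy of $D'$ fixing the finitely many points of the orbit segment makes this arc smooth, and it extends to an ambient isotopy fixing the strands. The resulting knot $K'$ is the image of $K$ under an orientation-preserving homeomorphism. It therefore has the same smooth knot type~\cite{Mo}. Comparing (\ref{anyarc}) for $K$ and $K'$, and letting $\epsilon\to0$, we get $c_k(X)=c_k(X')$. This completes the proof of Theorem~1.

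\section{Asymptotic invariants of pseudo-rotations}

Let $R_\alpha$ be the rotation of the closed disc $D^2$ by the angle $2\pi\alpha$. Fayad and Saprykina~\cite{FS}, refining the method of Anosov and Katok~\cite{AK}, proved the following. For every Liouville number $\alpha$ there is an ergodic area-preserving diffeomorphism $f$ of $D^2$ which is a $C^\infty$ limit of area-preserving conjugates of $R_\alpha$.

Let $\alpha>0$. Choose an area-preserving isotopy from the identity to $f$, stationary near its ends, with translation number $\alpha$ on $\partial D^2$. It defines a nowhere vanishing, volume-preserving, ergodic vector field on $D^2\times\R/\Z$, with return time $1$ and return map $f$. Embed this solid torus as a tubular neighbourhood of the torus knot $T(2,2n+1)$, $n\geq0$. We use the Seifert framing, a constant Jacobian, and the orientation for which positive rotations give positive braids. Call the resulting field $X_{n,\alpha}$. For $n=0$ the solid torus is unknotted.

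\begin{proposition} Suppose that $n=0$ or $\alpha>4n+2$. Then the numbers $c_k(X_{n,\alpha})$, $k\geq1$, are the positive elements of the set
$$S=\{2a+(2n+1)b+\alpha c\ :\ a,b,c\in\Z_{\geq0}\},$$
listed in increasing order.
\end{proposition}

\begin{proof} Write $f=\lim f_j$, where $f_j$ is an area-preserving conjugate of $R_{p_j/q_j}$ and the reduced fractions $p_j/q_j$ tend to $\alpha$. Correcting the isotopy by a $C^\infty$-small amount, we obtain fields $X_j\to X_{n,\alpha}$ with return maps $f_j$. For large $j$ their boundary translation number is $p_j/q_j$.

By Smale's theorem, an isotopy of $D^2$ from the identity to $f_j$ is determined up to homotopy by this number. Hence all orbits of $X_j$ but one have period $q_j$, and are isotopic in the solid torus to orbits of the rigid rotation. In $\R^3$ they are the $(q_j,p_j)$-cable $K_j$ of $T(2,2n+1)$.

These orbits can be chosen to equidistribute. Let $u$ be a continuous function on $D^2$, and $\eta>0$. By ergodicity, some Birkhoff average of $u$ under $f$ is within $\eta$ of the mean of $u$ in $L^1$. The same average under $f_j$ has this property for large $j$. Averaging it over the finite orbits of $f_j$ does not increase the $L^1$ distance, and yields the orbit averages of $u$. These averages thus converge in measure to the mean of $u$. A diagonal argument over a countable dense set of functions gives the required orbits.

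By Proposition~2, $c_k(X_{n,\alpha})=\lim\delta_k(K_j)/q_j$. For large $j$, the knot $K_j$ is algebraic, with semigroup generated by $2q_j$, $(2n+1)q_j$ and $p_j$. As $\alpha$ is irrational, the $k$-th positive element of this semigroup, divided by $q_j$, tends to the $k$-th positive element of $S$. Lemma~1(iii) finishes the proof.
\end{proof}

For $n=0$ we obtain the numbers $a+\alpha c$ in increasing order. These are the ECH capacities of the ellipsoid with parameters $1$ and $\alpha$, see~\cite{Hu}.

\begin{proof}[Proof of Theorem~2] The set $S$ has $r^2/(2\alpha)+O(r)$ elements below $r$. So $c_k^2/(2k)\to\alpha$, and $\Hel(X_{n,\alpha})=\alpha$ by Theorem~3, whose proof does not use this section.

Given $k$, choose a Liouville number $\alpha>4k+2$. The fields $X_{k-1,\alpha}$ and $X_{k,\alpha}$ both have helicity $\alpha$, and both have $c_j=2j$ for $j<k$. But $c_k=2k-1$ for the first and $c_k=2k$ for the second.

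For the last statement, let $\alpha$ range over the Liouville numbers between $k-1$ and $k$. Then $c_j(X_{0,\alpha})=j$ for $j<k$, while $c_k(X_{0,\alpha})=\alpha$ varies. So $c_k$ is not a linear combination of $c_1,\ldots,c_{k-1}$.
\end{proof}

\section{The Weyl law}

We will reduce an orbit knot to a single torus knot and many links of small bridge number. For $a\geq1$ and $b\in\Z$, let $T(a,b)$ be the closure of the braid $(\sigma_1\cdots\sigma_{a-1})^b$. For $t\geq0$ put $E(t)=T(n,n+1)$, where $n=\lfloor\sqrt t\rfloor+1$, and for $t<0$ put $E(t)=-E(-t)$.

The semigroup generated by $n$ and $n+1$ has $s_k=ln+i$ for $k=\frac12l(l+1)+i$ and $0\leq i\leq l<n$. For larger $k$ we have $s_k-k=\frac12n(n-1)\leq k$. Hence Lemma~1(iii) gives, with universal constants,
\begin{equation}
\delta_k(E(t))=\sqrt{2kt_+}+O(\sqrt{|t|}+k),\qquad 2\tau(E(t))=t+O(\sqrt{|t|}+1).
\label{square}
\end{equation}

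A \emph{ribbon graph} $R$ is an oriented surface in $S^3$ made of finitely many discs and directed bands. An \emph{$n$-link on $R$} is a link $L\subset R$ which runs through each band at most $n$ times, in the given direction, and has no component inside a disc. Let $w(L)$ be the linking number of $L$ with its push-off along the normal of $R$. The next lemma rests on the cutting and pasting of torus links in~\cite{B1} and~\cite{B2}.

\begin{lemma}
\begin{enumerate}
\item[i)] $d(E(s)\sqcup E(t),E(s+t))\leq C(1+\sqrt{|s|}+\sqrt{|t|})$.
\item[ii)] For $n\geq1$, every $n$-link $L$ on a ribbon graph $R$ satisfies $|w(L)|\leq C_Rn^2$ and $d(L,E(w(L)))\leq C_Rn$.
\end{enumerate}
\end{lemma}

\begin{proof} The closure of a product of two braids on $a$ strands is $a$ moves away from the split union of their closures. In particular,
\begin{equation}
d\big(T(a,b+b'),T(a,b)\sqcup T(a,b')\big)\leq a.
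\label{cut}
\end{equation}
We claim that for positive integers
$$d(T(a,b),T(a',b'))\leq|ab-a'b'|+a+b+a'+b'.$$
If $a\geq a'$ and $b\geq b'$, this follows by deleting crossings and using $T(a,b)=T(b,a)$. If $a>a'$ and $b<b'$, split off $T(a',b)$ from both links, with $a'+b$ moves in all. This leaves $T(a-a',b)$ and $T(a',b'-b)$. The difference of the products is unchanged, and the sum of the four parameters has dropped by $a'+b$. The claim follows by induction and symmetry.

Consequently,
\begin{equation}
d(T(a,b),E(t))\leq C(|ab-t|+a+|b|)
\label{reshape}
\end{equation}
for all $a\geq1$, $b\in\Z$ and $t\in\R$. (If $bt\leq0$, reduce both links to the unknot.) For (i), take $a=\lfloor\sqrt{|s|+|t|}\rfloor+1$. Replace $E(s)$ and $E(t)$ by $T(a,\lfloor s/a\rfloor)$ and $T(a,\lfloor t/a\rfloor)$, join these by (\ref{cut}), and apply (\ref{reshape}) again.

For (ii), fix a diagram of $R$ in which the bands lie flat. Where $a$ strands cross $b$ strands, $a+b$ moves split off the link $T(a,\pm b)$ and leave the oriented smoothing~\cite[Section~3]{B1}. After this is done at every crossing of bands, a trivial link with at most $C_Rn$ components remains. The sum of the numbers $\pm ab$ is $w(L)$. Now apply (\ref{reshape}) and (i).
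\end{proof}

\begin{proof}[Proof of Theorem~3] Take a cube containing $G$ in its interior and subdivide it dyadically, so that there are $8^j$ cubes of generation $j$. For almost every $x$, the orbit of $x$ is equidistributed, misses all edges and is transverse to all faces. By Birkhoff's theorem, we may also assume that it crosses each face, in each direction, with frequency equal to the flux in that direction. Fix such an $x$. Let $K$ be its orbit up to time $T$, closed up in general position as in (c).

Fix $J\geq1$. For large $T$ and all $j\leq J$, the knot $K$ meets the boundary of each cube of generation $j$ at most $C4^{-j}T$ times. It spends time at most $C8^{-J}T$ in each cube $Q$ of generation $J$. Lemma~2 then gives
\begin{equation}
b(K\cap Q)\leq C4^{-J}T.
\label{small}
\end{equation}
Here and below, $C$ is independent of $J$.

\emph{Step 1: lattice models.} Near the centre of each face, mark two disjoint oriented segments, called \emph{ports}, one for each direction of crossing. Inside a cube, join each of the six entrance ports to each of the six exit ports by a band which respects their orientations. We arrange that the cores of these $36$ bands form a trivial tangle. All choices are made in the same way for all cubes, up to translation and scaling.

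For each $j$, this gives a ribbon graph in the cubes of generation $j$. Let $K_j$ be a link on it which crosses every face, in each direction, as often as $K$ does. It exists because as many strands enter a cube as leave it. We distribute the strands among the bands by a fixed rule. The tangles of $K_j$ in the cubes are trivial, and $K_0$ is empty.

An isotopy preserving all cubes of generation $J$ moves the intersections of $K$ with their faces onto the ports. By Lemma~3(i) and (\ref{small}),
\begin{equation}
d(K,K_J\sqcup W)\leq C2^JT,
\label{fine}
\end{equation}
where $W$ is a split union of $8^J$ links of bridge number at most $C4^{-J}T$.

\emph{Step 2: reduction to a torus knot.} Let $j<J$. On each face of generation $j$, slide the ports of its four quarters side by side onto its own ports, by a fixed isotopy. Then apply Lemma~3(i) to $K_{j+1}$ in each cube $Q$ of generation $j$. With $C4^{-j}T$ moves per cube, we obtain the split union of $K_j$ and one link $L_Q$ for each $Q$.

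All the $L_Q$ lie on copies of one ribbon graph, which does not depend on $Q$ or $j$. By Lemma~6(ii), another $C4^{-j}T$ moves turn $L_Q$ into $E(w_Q)$, where $|w_Q|\leq C16^{-j}T^2$.

Let $t_Q$ be the sum of $w_{Q'}$ over all dyadic cubes $Q'\subset Q$ of generation less than $J$. For $Q$ of generation $j$,
$$|t_Q|\leq CT^2\sum_{i\geq j}8^{i-j}16^{-i}\leq C16^{-j}T^2.$$
We merge the torus knots by Lemma~6(i), from the small cubes to the large ones. At $Q$ we merge $E(w_Q)$ with the knots $E(t_{Q'})$ of its eight children. This gives $E(t_Q)$ and takes $C4^{-j}T$ moves. Let $t_J$ be the value reached at the largest cube. Since $\sum_{j<J}8^j4^{-j}<2^J$, we get
\begin{equation}
d(K_J,E(t_J))\leq C2^JT,\qquad|t_J|\leq CT^2.
\label{coarse}
\end{equation}
Combining (\ref{fine}) and (\ref{coarse}) with (\ref{lip}) and (\ref{split}), we find
\begin{equation}
|\delta_k(K)-\delta_k(E(t_J))|\leq C(2^J+k4^{-J})T.
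\label{main}
\end{equation}

\emph{Step 3: identification of $t_J$.} We claim that
\begin{equation}
\limsup_{T\to\infty}\Big|\frac{t_J}{T^2}-\Hel(X)\Big|\leq C2^{-J}.
\label{hel}
\end{equation}
By Lemma~6(ii), $K_J$ is within $C_JT$ moves of $E(w(K_J))$. Comparing with (\ref{coarse}), and using $\tau$ and (\ref{square}), we get $|t_J-w(K_J)|\leq C_JT$.

Let $z_J$ be the $1$-cycle in the dual lattice whose coefficients are the algebraic intersection numbers of $K$ with the faces of generation $J$. Let $z_J'$ be its translate by half the diagonal of a cube. Deform the ribbon graph onto the dual lattice, and its push-off onto the translated lattice. We choose the deformations periodic, and independent of $J$ up to scaling. Then a bounded number of pairs of bands pass through each other per cube, and each passage changes the linking number by at most $(C4^{-J}T)^2$. Thus
$$|w(K_J)-\operatorname{lk}(z_J,z_J')|\leq C2^{-J}T^2.$$

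As $T\to\infty$, the coefficients of $z_J/T$ converge to the signed fluxes through the faces. So $\operatorname{lk}(z_J,z'_J)/T^2$ has a limit $\ell_J$. The Gauss integral for $\ell_J$ is a Riemann sum for the integral defining $\Hel(X)$. The singularity of the kernel does no harm: the two limiting cycles are half a side length apart and have mass $O(8^{-J})$ per cube, so pairs of points at distance less than $r$ contribute $O(r)$, uniformly in $J$. Hence $\ell_J\to\Hel(X)$.

Finally, for $J'>J$ and large $T$, the difference $t_{J'}-t_J$ is the sum of $w_Q$ over the generations $J,\ldots,J'-1$. It is at most $C2^{-J}T^2$ in absolute value. Applying the above estimates to $J'$ and letting $J'\to\infty$ proves (\ref{hel}).

\emph{Step 4: conclusion.} Divide (\ref{main}) by $T$ and let $T\to\infty$. By Proposition~2, (\ref{square}) and (\ref{hel}),
$$\Big|c_k(X)-\sqrt{2k\Hel(X)_+}\Big|\leq C\big(2^J+k4^{-J}+\sqrt k\,2^{-J/2}\big).$$
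Choose $J$ with $k^{1/3}<2^J\leq2k^{1/3}$. Then each of the three terms is $O(k^{1/3})$. The formula for the helicity follows, since $\Hel(\bar X)=-\Hel(X)$.
\end{proof}

\end{document}
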